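\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{ft}[thm]{Fact}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathcal H}
\newcommand{\XX}{\mathcal X}
\newcommand{\UU}{\mathcal U}
\newcommand{\VV}{\mathcal V}
\newcommand{\PP}{\mathcal P}
\newcommand{\Rat}{{\rm Rat}}
\newcommand{\Hd}{{\rm H.dim}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\ov}{\overline}

\title{Boundaries of the hyperbolic components of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Hausdorff dimension of the boundary of every hyperbolic component in the space $\Rat_d$ of rational maps and in the space $\PP_d$ of polynomials. Unless the component is of disjoint type, its boundary has full dimension. The component may be unbounded, and its Julia sets may be disconnected. This extends a theorem of Gao, Wang and Wang on the bounded components of $\PP_d$, and settles a conjecture of Milnor for both spaces.
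\end{abstract}

\maketitle

\section{Introduction}

Fix $d\geq2$. Let $\XX$ be either the space $\Rat_d$ of rational maps of degree $d$, or the space $\PP_d$ of monic centered polynomials of degree $d$. Its real dimension $\dim\XX$ is $4d+2$ or $2d-2$. For polynomials, the words \emph{critical point} and \emph{cycle} refer to those in $\mathbb C$, but the basin of infinity counts as an attracting basin. A map in $\XX$ then has $N=2d-2$ or $N=d-1$ critical points.

Let $\HH\subset\XX$ be a hyperbolic component whose maps have $m$ attracting cycles. It is of \emph{disjoint type} if $m=N$. Milnor \cite{Mb} proved that $\partial\HH$ is then semi-algebraic, so its dimension is $\dim\XX-1$. He conjectured that the Hausdorff dimension of $\partial\HH$ exceeds its topological dimension unless every boundary map has an indifferent cycle \cite[Conjecture 2b]{Mb}; see also \cite{CWY}. Gao, Wang and Wang \cite{GWW} proved that $\Hd(\partial\HH)=2d-2$ for the \emph{bounded} components of $\PP_d$ with $m<N$. We treat all the remaining components of both spaces.

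\begin{thm}\label{main}
Let $\HH$ be a hyperbolic component of $\Rat_d$ or of $\PP_d$ which is not of disjoint type. Then
$$\Hd(\partial\HH)=\dim\XX .$$
\end{thm}

The boundary of an open set has topological dimension at most $\dim\XX-1$, so the conjecture holds in both spaces. In the moduli space of rational maps the corresponding dimension is $4d-4$.

Theorem \ref{main} comes from a local statement. Let $\mathfrak M_l$ be the set of \emph{$l$-Misiurewicz} maps: they have no indifferent cycle and exactly $l$ critical points in the Julia set, and the $\omega$-limit sets of these points contain no critical point. Let $\partial_{\rm acc}\HH$ be the set of boundary points at which some path in $\HH$ lands. We write $\Hd(E,g)$ for the infimum of $\Hd(E\cap\mathcal N)$ over the neighborhoods $\mathcal N$ of $g$.

\begin{thm}\label{local}
Suppose that $1\leq m<N$. There is a geometrically finite map $g_0\in\partial\HH$, with $m$ parabolic cycles, such that
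$$\Hd(\partial_{\rm acc}\HH\cap\mathfrak M_l,\,g_0)=\dim\XX\qquad\text{for all }1\leq l\leq N-m.$$
\end{thm}

The range of $l$ is optimal, since a boundary map without indifferent cycles keeps the $m$ attracting cycles. The hypothesis $m\geq1$ excludes only the polynomial shift locus, for which Theorem \ref{main} follows from known results.

For bounded components of $\PP_d$, Theorem \ref{local} is proved in \cite{GWW} with the set of points where $\partial\HH$ is locally connected in place of $\partial_{\rm acc}\HH$. That refinement does not extend to all components.

\begin{pro}\label{nlc}
The boundary of the shift locus of $\PP_3$ is not locally connected at any of its points in $\mathfrak M_1$.
\end{pro}

We do not recover the local connectivity theorem of \cite{GWW}, and we leave open whether it has an analogue in $\Rat_d$.

The proof in \cite{GWW} uses the compactness of $\ov\HH$, Blaschke models for the Fatou components, and external rays. None of these is available for a general component of $\Rat_d$. We proceed in three steps.
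\begin{itemize}
\item Surgery inside $\HH$ makes all but $m$ critical orbits finite. The multipliers then parameterize an algebraic variety, which forces most parabolic limits to exist. Near such a limit we find a Misiurewicz map on $\partial\HH$ (Proposition \ref{seed}).
\item We deform this map towards a second parabolic limit. This produces Cantor repellers of dimension close to $2$, each at the ends of a tree of paths in an attracting basin (Proposition \ref{large}).
\item We slide the critical orbits along these trees. The maps stay hyperbolic on the way, so the limits lie on the boundary of the given component (Proposition \ref{transfer}).
\end{itemize}

\vspace{5pt}
\noindent\textbf{Structure of the paper.} Section \ref{s2} constructs parabolic limits. Sections \ref{s3}, \ref{s4} and \ref{s5} carry out the three steps. The results above are proved in Section \ref{s6}.

\vspace{5pt}
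\noindent\textbf{Notes and references.} The plan of deforming a Misiurewicz boundary map towards a parabolic one is taken from \cite{GWW}. The passage from hyperbolic sets to parameter space goes back to Shishikura \cite{S}; see also \cite{T,Mc2,G}. The exponent $2q/(q+1)$ in Section \ref{s4} is the one McMullen \cite{Mc1} obtained from rank-two cusps. We give a direct proof because we must also locate the repeller. Our use of algebraicity follows Milnor \cite{Mb}, the limits of rays in Lemma \ref{escape} are in the spirit of Petersen and Ryd \cite{PR}, and the trees are coding trees as in \cite{PZ}. Theorem \ref{main} fails in some subfamilies with superattracting cycles \cite{CWY}. Standard facts on Fatou components and external rays are taken from \cite{M}.

\section{Reduced maps and their parabolic limits}\label{s2}

Until the end of Section \ref{s5} we assume $1\leq m<N$ and put $r=N-m$. Simple critical points and periodic points are followed holomorphically under perturbation, and $g^n(c)$ means $g^n(c(g))$.

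\subsection{Reduced maps}

\begin{defi}
A map $f\in\XX$ is \emph{reduced} if it has exactly $m$ attracting cycles, its critical points are simple, exactly $m$ of them have infinite orbits, and the orbit of no critical value contains a critical point.
\end{defi}

The multipliers $\lambda_1,\dots,\lambda_m$ of these cycles are nonzero, so each cycle attracts exactly one infinite critical orbit. The other critical points $c_1,\dots,c_r$ are strictly preperiodic. Thus $f$ is subhyperbolic, and $J(f)$ has zero area.

Mark a point $\alpha_i$ on the $i$-th attracting cycle, and one point on each further cycle on which some $c_j$ lands. Choose $n_j\geq1$ so that $x_j=f^{n_j}(c_j)$ is a marked point. In the rational case, conjugate $f$ so that a critical point $c_0$ with infinite orbit satisfies $(c_0,f(c_0),f^2(c_0))=(\infty,0,1)$. For $g$ near $f$ put
$$u_j(g)=g^{n_j}(c_j)-x_j(g),\qquad \nu(g)=(c_0,g(c_0),g^2(c_0)),\qquad \Psi=(\lambda,\nu,u).$$
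For polynomials $\nu$ is omitted. The source and target of $\Psi$ have the same dimension.

Suppose that $\Psi$ is locally biholomorphic at a map where $u=0$. A \emph{box} around this map is a small neighborhood $\UU=\Psi^{-1}(\VV\times\mathbb D_\varepsilon^r)$, where $\VV$ is a polydisk in the variables $(\lambda,\nu)$.

\begin{ft}\label{solve}
Fix $(\lambda,\nu)\in\VV$. Let $\Gamma_1,\dots,\Gamma_r$ be holomorphic functions on the corresponding slice of $\UU$, with $|\Gamma_j-x_j|<\varepsilon/10$. Then the system $g^{n_j}(c_j)=\Gamma_j(g)$, $1\leq j\leq r$, has a unique solution in the slice. It depends continuously on $(\lambda,\nu)$ and on the $\Gamma_j$.
\end{ft}

\begin{proof}
By Cauchy's estimate, $u\mapsto(\Gamma_j-x_j)_j$ is a uniform contraction of the closed polydisk of radius $\varepsilon/10$.
\end{proof}

\subsection{Deforming the multipliers}\label{deform}

Let $f$ have $m$ attracting cycles, with periods $\ell_i$ and multipliers $\lambda_i=e^{\tau_i^0}\neq0$. The whole basin of the $i$-th cycle carries a holomorphic \emph{Koenigs function} $\kappa_i$, with simple zeros on the cycle, such that $\kappa_i\circ f=\rho_i\kappa_i$ and $\rho_i^{\ell_i}=\lambda_i$. Let $\mathbb H$ be the left half-plane. For $\tau\in\mathbb H^m$, consider the invariant Beltrami differential equal to
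$$\frac{\tau_i-\tau_i^0}{\tau_i+\ov{\tau_i^0}}\cdot\frac{\ov{d\log\kappa_i}}{d\log\kappa_i}$$
on the $i$-th basin and to zero elsewhere. Let $h_\tau$ integrate it, fixing $0,1,\infty$ in the rational case and equal to $z+o(1)$ at infinity in the polynomial case. Then $f_\tau=h_\tau\circ f\circ h_\tau^{-1}\in\XX$ is holomorphic in $\tau$ and has multipliers $e^{\tau_i}$. If $f$ is reduced, or lies in $\HH$, the same holds for $f_\tau$.

Suppose that $f$ is reduced and $f_k\to f$. The Beltrami differentials converge almost everywhere, because $J(f)$ has zero area. Hence the conjugacies converge uniformly, and $(f_k)_\tau\to f_\tau$.

\begin{lem}\label{trans}
The map $\Psi$ is locally biholomorphic at every reduced map $f$.
\end{lem}

\begin{proof}
We use the following theorem \cite[Theorem 3.2]{LSS}. Let $f$ be a rational map, not a flexible Latt\`es map, with $s$ distinct critical points. Let $\zeta$ be the largest number of them with pairwise disjoint infinite orbits. Then $f$ satisfies $s-\zeta$ relations $f^a(c)=f^b(c')$ whose differentials are independent on the manifold of rational maps with the same critical multiplicities.

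In $\Rat_d$ this gives $r$ relations. They involve only $c_1,\dots,c_r$, with $a,b\geq1$. The orbits of the critical values are noncritical. So, along a tangent vector annihilated by all $du_j$, each point $g^a(c_j)$ with $a\geq1$ moves to first order like the preperiodic point continuing $f^a(c_j)$. Such a vector preserves every relation to first order. Hence $du_1,\dots,du_r$ are independent. For a polynomial the theorem gives $r+1$ relations, counting the critical point $\infty$. The condition that this point is fixed cuts out the M\"obius conjugates of polynomials, and the same conclusion follows on $\PP_d$.

Finally, the M\"obius conjugates of the maps $f_\tau$ (for polynomials, the maps $f_\tau$ themselves) lie in $\{u=0\}$ and give a holomorphic right inverse of $(\lambda,\nu)$. So $d\Psi$ is onto.
\end{proof}

\subsection{Parabolic limits}

\begin{lem}\label{limit}
Let $f$ be reduced. There is a nonzero polynomial $Q$ on $\mathbb C^m$ with the following property. If $\theta\in(i\mathbb R)^m$ and $Q(e^{\theta_1},\dots,e^{\theta_m})\neq0$, then $\tau\mapsto f_\tau$ extends holomorphically to a neighborhood of $\theta$. At $f_\theta$:
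\begin{enumerate}
\item the marked cycles are distinct, keep their periods, and have multipliers different from $1$;
\item the critical points are simple, and the orbits of the values $f_\theta(c_j)$ contain no critical point;
\item $u=0$, and $\Psi$ is locally biholomorphic.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the maps $g\in\XX$ together with a marking of the critical points and of finite periodic points as above. Those which satisfy (1)--(3) and $\nu(g)=\nu(f)$ form a smooth quasi-projective variety $Y$ of dimension $m$. By Lemma \ref{trans}, it contains all $f_\tau$ with $\tau\in\mathbb H^m$. The morphism $\lambda:Y\to\mathbb C^m$ is locally biholomorphic. Hence it is a finite covering over the complement of a hypersurface $\{Q=0\}$. For a small ball $B$ around $\theta$, the maps $f_\tau$ with $\tau$ in the connected set $B\cap\mathbb H^m$ lie in a single sheet. This sheet gives the extension.
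\end{proof}

We call $f_\theta$ a \emph{parabolic limit} of $f$ if moreover each $e^{\theta_i}$ is a root of unity, say of order $q_i\geq2$. Such $\theta$ are dense in $(i\mathbb R)^m$, even if all $q_i$ are required to be large. A parabolic limit has at most $m$ infinite critical orbits, and every cycle of attracting petals attracts one. So it is geometrically finite, it has exactly $q_i$ petals at $\alpha_i$, and all its cycles other than those of the $\alpha_i$ are repelling.

Fix $i$ and drop it from the notation. For $g$ near $f_\theta$, let $F=g^{\ell q}$ and let $G$ be the local inverse of $F$ at $\alpha$. Remove the nonresonant terms of $g^\ell$ up to order $2q$, and rescale. This gives a coordinate $z$ centered at $\alpha$, holomorphic in $g$, in which
\begin{equation}\label{nf}
F(z)=\lambda^qz\big(1+z^q+O(z^{2q})\big).
\end{equation}
Put $w=-1/(qz^q)$ and $\Lambda=\lambda^{-q^2}$. Then
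\begin{equation}\label{aff}
w\circ F=\Lambda(w+1)+E_+,\qquad w\circ G=\Lambda^{-1}w-1+E_-,
\end{equation}
with $E_\pm=O(|w|^{-1})$ and $dE_\pm/dw=O(|w|^{-2})$, uniformly in $g$. Fix $R$ so large that these formulas hold for $|w|\geq R$, with both error terms at most $1/8$. Let
$$\Pi_+=\{z;\ \re w>R\},\qquad \Pi_-=\{z;\ \re w<-R\}.$$

\section{Misiurewicz maps on $\partial\HH$}\label{s3}

We need a boundary map together with a record of how $\HH$ approaches it.

\begin{defi}\label{attached}
A reduced map $f$ is \emph{attached to $\HH$} if all $x_j$ are repelling, and there are periods $p_j$ of the $x_j$ (not necessarily the least) and maps $f_k\in\HH$ tending to $f$ with the following property. For each $j$ and each neighborhood $B$ of $x_j$ there are integers $s_k\geq0$ such that the points
$$f_k^{n_j+sp_j}(c_j),\qquad 0\leq s\leq s_k,$$
lie in $B$ for large $k$, and the last of them converges to a point of the Fatou set of $f$.
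\end{defi}

Such a map lies in $\partial\HH$. By the uniform convergence in Section \ref{deform}, if $f$ is attached to $\HH$ then so is every $f_\tau$ with $\tau\in\mathbb H^m$.

\begin{pro}\label{seed}
There is a reduced map attached to $\HH$.
\end{pro}

\subsection{Moving a critical value}\label{move}

A set is \emph{wandering} if it is disjoint from all its forward images. Let $f\in\HH$, let $c$ be a simple critical point, and let $v=f(c)$. Let $\gamma$ be a wandering arc in the Fatou set from $v$ to a point $v'$. Assume that $\gamma$ avoids the orbits of the values of all other critical points. We describe how to \emph{move $v$ along $\gamma$}.

The arc avoids the attracting cycles, and all the orbits involved accumulate only there. So a thin closed Jordan neighborhood $V'$ of $\gamma$ has the same two properties as $\gamma$. Let $V$ be the component of $f^{-1}(V')$ containing $c$. Then $f:V\to V'$ has degree two. The orbits of $V'$ and of the other critical points never meet $V$.

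Take a smooth isotopy $\chi_t$, supported inside $V'$, with $\chi_0={\rm id}$ and $\chi_1(v)=v'$. Replace $f$ on $V$ by $\chi_t\circ f$. Each orbit visits $V$ at most once. Pulling back the standard structure and integrating therefore gives a path of maps $f_t\in\XX$. They are hyperbolic, so $f_1\in\HH$.

The straightening map $h$ of $f_1$ is a conformal conjugacy on the set of Fatou points whose orbits avoid $V$. So the multipliers and the other critical orbits are unchanged, as are the Koenigs and B\"ottcher coordinates on this set. The new critical value is $h(v')$. We keep the same notation after each move.

If the orbit of $c$ is infinite and disjoint from the other critical orbits, we can move $v$ to any point of a small disk around it. We call this a \emph{small move}.

\subsection{Making critical orbits finite}

\begin{lem}\label{capture}
There is $f\in\HH$ with simple critical points such that:
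\begin{enumerate}
\item the orbit of no critical value contains a critical point;
\item each attracting cycle attracts exactly one infinite critical orbit;
\item in the polynomial case, the escaping critical orbits are pairwise disjoint.
\end{enumerate}
\end{lem}

\begin{proof}
Outside countably many proper algebraic subsets, the critical points are simple and have infinite, pairwise disjoint orbits. Start with such a map in $\HH$. By Section \ref{deform}, we may assume that each $\arg\lambda_i/2\pi$ is irrational. We treat one cycle at a time and drop the index $i$. After small moves we may assume:
\begin{equation}\label{args}
\text{the numbers $\rho^k\kappa(c)$ have pairwise distinct arguments,}
\end{equation}
where $k\in\mathbb Z$ and $c$ runs over the critical points in the basin.

\emph{Step 1. Some wandering arcs.} A maximal linearization disk of $f^\ell$ has a critical point of $f^\ell$ on its boundary \cite[\S8]{M}. Hence there are a point $\alpha$ of the cycle, a critical point $c^*$ of $f$, and an arc from $\alpha$ to $c^*$ which $\kappa$ maps homeomorphically onto $[0,\kappa(c^*)]$. Add to this arc the second lift, from $c^*$, of its image under $f$. We get an arc $e$ from $\alpha$ to a point $a_0\neq\alpha$ with $f(a_0)=f(\alpha)$. By \eqref{args}, $e$ contains no postcritical point.

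Put $T=f^\ell$. If $T^k(p)=\alpha$, let $e_k(p)$ be the lift of $e$ under $T^k$ starting at $p$. Distinct lifts under $T^k$ are disjoint. The function $\kappa$ vanishes at the ends of $e_k(p)$, and elsewhere on it has the argument of $\lambda^{-k}\kappa(c^*)$. Let $a_k$ be the other end of $e_k(\alpha)$. It reaches $\alpha$ after exactly $k+1$ steps of $T$, and $T(a_k)=a_{k-1}$ for $k\geq1$.

Let $n=2r$. For $r\leq k<n$ define
$$\sigma_k=e_k(\alpha)\cup e_n(a_k).$$
This is an arc from $\alpha$ to a point $y_k$. The $r$ points $y_k$ are distinct, and each reaches $\alpha$ after exactly $n+1$ steps. So no orbit contains two of them.

We claim that $\sigma_k\setminus\{\alpha\}$ is wandering. It lies in the Fatou component of $\alpha$, so only the iterates of $T$ matter. Compare the arguments of $\kappa$ and, at its zeros, the numbers of steps needed to reach $\alpha$. The only possible intersection is between $e_k(\alpha)$ and
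$$T^{n-k}(e_n(a_k))=e_k(a_{2k-n}).$$
These are distinct lifts under $T^k$, which proves the claim.

Let $\Xi$ be the union of the arcs $\sigma_k$ and all their forward images. It is compact. By \eqref{args}, it avoids the orbit of every critical point $c\neq c^*$. Also $\sigma_k$ avoids the orbit of $f(c^*)$, and $\sigma_k\setminus\{\alpha\}$ avoids $f^s(\Xi)$ for large $s$.

\emph{Step 2. The moves.} There are at most $r$ critical points $c\neq c^*$ in the basin. We treat them in turn, with a different $k$ for each. All modifications will be made off $\Xi$, so that $\Xi$ and the properties above persist.

Let $B$ be a small disk around $v=f(c)$. Near $\alpha$, the arc $\sigma_k$ is a radial segment in the Koenigs coordinate. Since the rotation is irrational, $f^s(B)$ meets $\sigma_k\setminus\{\alpha\}$ for arbitrarily large $s$. Fix a large such $s$, and make a small move so that $f^s(v)\in\sigma_k\setminus\{\alpha\}$.

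Let $\gamma$ be a lift under $f^s$, starting at $v$, of the subarc of $\sigma_k$ from $f^s(v)$ to $y_k$. Since $f^s(\gamma)\subset\sigma_k\setminus\{\alpha\}$, the arc $\gamma$ is wandering and avoids the infinite orbits of the other critical values. Since $s$ is large, it also avoids $\Xi$ and the finite critical orbits. Move $v$ along $\gamma$.

The orbit of $c$ now passes through $y_k$, so it is finite. It contains no critical point treated earlier, since it would then contain two of the points $y_k$. By Section \ref{move}, no orbit of a critical value contains $c$. When all $c\neq c^*$ have been treated, (1) and (2) hold in this basin. The other basins are unaffected.
\end{proof}

\subsection{Escaping critical points}

For a polynomial $g$, let $R_g(t)$ be the point of potential $t$ on the external ray of angle $0$. Suppose that $J(g)$ is connected and that this ray lands at a repelling point. Then for $f$ near $g$ the ray is smooth and lands at a point $R_f(0)$. Moreover $R_f(t)$ is continuous in $(f,t)$ for $t\geq0$, and holomorphic in $f$ \cite[Expos\'e VIII]{DH}. We call this the \emph{stability of the ray}.

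\begin{lem}\label{escape}
There are a reduced map $f$ and maps $f_k\in\HH$ tending to $f$, with the same $\lambda$ and $\nu$, such that each index $j$ is of one of two kinds:
\begin{enumerate}
\item[(a)] $x_j$ is attracting, and $u_j(f_k)=0$ for all $k$;
\item[(b)] $\XX=\PP_d$, $x_j=R_f(0)$ is repelling, and $f_k^{n_j}(c_j)=R_{f_k}(t_{j,k})$ with $0<t_{j,k}\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with the map of Lemma \ref{capture}. If no critical point escapes, it is reduced and we take a constant sequence. Otherwise call it $f_1$, and let $v_1,\dots,v_e$ be the escaping critical values.

Choose $n$ so that all $f_1^n(v_j)$ have higher potential than every critical point. After small moves, their B\"ottcher coordinates are $\exp(t_j+2\pi i\theta_j)$, where the $\theta_j$ are distinct reduced fractions with the same denominator $d^b>1$. Thus, modulo $1$,
\begin{equation}\label{angles}
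\theta_j\neq0,\qquad d^b\theta_j=0,\qquad d^k\theta_i\neq\theta_j\quad(i\neq j,\ k\geq0).
\end{equation}
In particular the ray of angle $0$ meets no critical point. So $t\mapsto R_{f_1}(t)$ extends to a holomorphic map $\psi$ near $(0,\infty)$, univalent near each compact subinterval.

Let $f_s=h_s\circ f_1\circ h_s^{-1}\in\HH$, $0<s\leq1$, be the stretching deformation \cite{BH}. Here $h_s$ is conformal off the basin of infinity, and it multiplies potentials by $s$ while preserving angles. The family is bounded in $\PP_d$. Along a sequence $s\to0$ it converges to a polynomial $f$ with connected Julia set. The $m$ attracting cycles persist with the same multipliers.

On the interior of the filled Julia set of $f_1$, the univalent maps $h_s$ subconverge to a map $h$ with $h\circ f_1=f\circ h$. The immediate basins of $f_s$ contain fixed disks around the attracting points of $f$, so $h$ is nonconstant on them, and hence on every component. By Hurwitz's theorem $h$ is injective. The non-escaping critical points therefore keep the properties listed in Lemma \ref{capture}. The other $e$ critical points are not attracted by any attracting cycle of $f$, since that is an open condition.

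\emph{Step 1. The points $v_j$ become preperiodic.} The maps $\psi_s(x+iy)=h_s(\psi(x+isy))$ are holomorphic. For small $s$ they are defined and univalent on any given compact subset of the right half-plane. They satisfy
$$f_s(\psi_s(\zeta))=\psi_s(d\zeta),\qquad \psi_s(t)=R_{f_s}(st),\qquad f_s^{n+b}(v_j)=\psi_s(d^bt_j).$$
Pass to a limit $\psi_0$, which takes values in the filled Julia set of $f$. We claim that $\psi_0$ is constant.

If not, it is univalent and its image lies in an invariant bounded Fatou component $\Omega$. This component is not attracting, since the points $\psi_s(\zeta)$ escape. It is not a Siegel disk, since the points $\psi_0(\zeta)$ are not recurrent. So it is parabolic. Let $\Phi:\Omega\to\mathbb C$ be its Fatou coordinate and put $\chi=\Phi\circ\psi_0$. Then $\chi(d\zeta)=\chi(\zeta)+1$. The map $\chi$ is injective, because any two orbits eventually enter a petal on which $\Phi$ is injective. Hence $L=\chi((0,\infty))$ is a simple curve, invariant under integer translations, which divides $\mathbb C$ into two simply connected domains.

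Every critical point $c\in\Omega$ is one of the $e$ formerly escaping ones, so $\Phi(c)\in L$. Inverse branches of $\Phi$ continue along every path avoiding the points $\Phi(c)-k$, $k\geq0$, and all these points lie on $L$. The branch $\psi_0\circ\chi^{-1}$, defined near $L$, therefore extends to both sides of $L$. This gives a nonconstant bounded entire function, which is absurd.

So $\psi_0$ is a fixed point $\beta$, and $f^{n+b}(v_j)=\beta$ for all $j$. Every critical orbit of $f$ is now finite or attracted. Hence $f$ has no indifferent cycle and exactly $m$ attracting cycles, and $\beta$ is repelling. The ray $R_f$ lands at a repelling fixed point, which equals $\beta$ by the stability of the ray.

\emph{Step 2. The map $f$ is reduced.} It remains to exclude a relation $f^k(v_i)=v_j$ with $i\neq j$ and $k\geq0$. Suppose there is one. Passing to a relation further along the orbit, we may assume that the orbit of $v_j$ contains no critical point. Then $f^{n+b}$ maps a neighborhood of $v_j$ univalently onto a neighborhood of $\beta$.

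For small $s$, the points $f_s^k(v_i)$ and $v_j$ lie in this neighborhood, and $f_s^{n+b}$ sends both into a short final piece of $R_{f_s}$. Pull back the piece of ray between their images and apply $f_s^n$. We get an arc from $f_s^{n+k}(v_i)$ to $f_s^n(v_j)$ which lies above all critical points and is mapped into $R_{f_s}$ by $f_s^b$. The B\"ottcher angle is constant on it. So $d^k\theta_i=\theta_j$, contradicting \eqref{angles}.
\end{proof}

\subsection{Proof of Proposition \ref{seed}}

Take $f$ and $f_k$ from Lemma \ref{escape}. Let $f_\theta$ be a parabolic limit of $f$, and let $\UU$ be a small box around it. We may assume that \eqref{nf} and \eqref{aff} hold on $\UU$ at every $\alpha_i$. We may also assume that each of the $m$ critical points other than the $c_j$ has an iterate in one of the regions $\Pi_+$, for all $g\in\UU$.

Let $\tau=\theta-(\epsilon,\dots,\epsilon)$ with $\epsilon>0$ small, and restrict to the slice of $\UU$ through $f_\tau$. On this slice each $\Lambda$ is real and greater than $1$. By \eqref{aff}, $F$ increases $\re w$ by at least $1/2$ on $\Pi_+$. So those $m$ critical points are attracted to the cycles of the $\alpha_i$, for every $g$ in the slice.

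For each $j$ we construct a path $\gamma_{j,g}:[0,\infty]\to\mathbb C$, holomorphic in $g$, which stays within $\varepsilon/10$ of $x_j(g)$. It will lie in an attracting basin for $t<\infty$ and end at a repelling periodic point. For $t\geq1$, the local inverse of the return map at that point will send $\gamma_{j,g}(t)$ to $\gamma_{j,g}(t+1)$.

Let $j$ be of kind (b). The ray $R_{f_\theta}$ lands at a fixed point which is repelling or has multiplier $1$. The second case is excluded, since the only non-repelling cycles are the marked parabolic ones. By stability, $R_g(0)=x_j(g)$ on $\UU$, after shrinking $\UU$ at the outset. Take $\gamma_{j,g}(t)=R_g(t_0d^{-t})$ with $t_0$ small.

Let $j$ be of kind (a), so $x_j=\alpha_i$. Put $\eta=q\epsilon$ and $z=\eta^{1/q}\zeta$. Then \eqref{nf} becomes
$$F(\zeta)=\zeta\big(1+\eta(\zeta^q-1)+O(\eta^2)\big),\qquad|\zeta|\leq3,$$
uniformly on the slice. Fix a small $\delta>0$ such that $\re((q+1)\zeta^q-1)\geq1$ on the disk $\Delta=\{|\zeta-1|\leq2\delta\}$. For small $\eta$ we have $|G'|\leq1-\eta/2$ on $\Delta$ and $G(1)=1+O(\eta^2)$. So $G$ contracts $\Delta$ towards a repelling fixed point of $F$. Moreover the disk $|\zeta|\leq1-\delta/2$ is attracted to $0$.

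Put $b=1-\delta$. The segment $I=[b,G(b)]$ has length $O(\eta)$, so it lies in both disks. Let $\gamma_{j,g}$ run through $[0,b],I,G(I),G^2(I),\dots$, each in unit time. It starts at $x_j(g)$, and its size in the original coordinate is $O(\epsilon^{1/q})$.

By Fact \ref{solve}, the system $g^{n_j}(c_j)=\gamma_{j,g}(t_j)$ has a unique solution in the slice, continuous in $(t_j)\in[0,\infty]^r$. When all $t_j$ are finite, the solution is hyperbolic. For large $k$, the map $(f_k)_\tau\in\HH$ is one of these hyperbolic solutions, because it tends to $f_\tau$ and the deformation preserves the relations (a) and (b). By connectedness, all solutions with finite $t_j$ lie in $\HH$.

The solution with all $t_j=\infty$ is reduced, by Lemma \ref{limit}(2) and the smallness of $\UU$. The solutions with $t_1=\dots=t_r=k$ show that it is attached to $\HH$. \qed

\section{Large hyperbolic sets on the boundaries of attracting domains}\label{s4}

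\begin{defi}
A \emph{repelling system for a basin $A$} of $f$ consists of a round disk $D$ in a holomorphic chart, a point $a\in D$, and $M\geq2$ univalent inverse branches $\varphi_1,\dots,\varphi_M$ of iterates of $f$, defined near $\ov D$, such that:
\begin{enumerate}
\item the sets $\varphi_i(\ov D)$ are pairwise disjoint and contained in $D$;
\item $a$ is joined to each $\varphi_i(a)$ by a path in $D\cap A$.
\end{enumerate}
If $|\varphi_i'|>\varrho$ on $\ov D$ for all $i$, we say that the system has \emph{exponent} $\log M/\log(1/\varrho)$.
\end{defi}

Condition (2) places the limit set at the ends of a tree in a single Fatou component.

\begin{pro}\label{large}
Let $f$ be attached to $\HH$, and let $f_\theta$ be a parabolic limit of $f$. Let $t<\min_i2q_i/(q_i+1)$. There are maps $f_\tau$, $\tau\in\mathbb H^m$, arbitrarily close to $f_\theta$, all of whose attracting basins have a repelling system of exponent greater than $t$.
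\end{pro}

\subsection{Pulling back along a path}

The next lemma is used here and in Section \ref{s5}. Let $g$ be a rational map. Let $P$ be a closed forward invariant set which contains the critical values and has at least three points. Let $G$ be the local inverse of an iterate of $g$ at a repelling or parabolic fixed point $y$ of that iterate. Suppose that $G^k\to y$ near a point $b\notin P$.

\begin{lem}\label{pull}
Let $\chi$ be an inverse branch of an iterate of $g$, defined near a closed disk $\ov D$, with $\chi(\ov D)\cap P=\emptyset$. Let $\sigma$ be a path outside $P$ from $b$ to a point of $\chi(D)$. Continue $G^k$ along $\sigma$ and then over $\chi(\ov D)$. The images of $\sigma$ and of $\chi(\ov D)$ shrink to $y$ as $k\to\infty$. For large $k$, each is the image of the previous one under $G$.
\end{lem}

\begin{proof}
The continuations exist and omit $P$, so they form a normal family on each disk of a chain covering $\sigma$ and on a neighborhood of $\chi(\ov D)$. They tend to $y$ near $b$, hence everywhere by Vitali's theorem. The last assertion follows because the iterate is injective near $y$.
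\end{proof}

\subsection{Orbits near a parabolic point}

We use the notation of \eqref{aff}. Fix $0<\delta<1$. Consider maps $g_n\to f_\theta$ with
\begin{equation}\label{Lam}
\Lambda=\exp\big(2\pi i/n+n^{\delta-2}\big),
\end{equation}
and put $K=\lceil n^{2-\delta}\rceil$. We write $F_n,G_n$ for the maps $F,G$ of $g_n$, expressed in the coordinate $z$.

\begin{lem}\label{orbit}
Let $L_\pm\subset\Pi_\pm$ be compact. There is $c>0$ such that, for large $n$:
\begin{enumerate}
\item for $z\in L_-$ and $0\leq k\leq2K$, the point $G_n^k(z)$ is defined and
$$|w(G_n^k(z))|\geq|\re w(z)|+\min\{k/2,n^{\delta/2}\};$$
\item for $z\in L_-$ and $K\leq k\leq2K$, we have $|(G_n^k)'(z)|\geq c\,n^{-1-1/q}$;
\item every point of $L_+$ tends to $0$ under $F_n$.
\end{enumerate}
\end{lem}

\begin{proof}
For $z\in L_\pm$ put $y_k=\pm w(F_n^{\pm k}(z))$ and $\mu=\Lambda^{\pm1}$. Then $\re y_0>R$. As long as $|y_k|\geq R$,
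$$y_{k+1}=\mu y_k+b+E_k,\qquad b=1+O(1/n),\qquad |E_k|\leq\min\{C/|y_k|,1/8\},$$
where $b$ does not depend on $k$. Let $k_0=\lceil\sqrt n\rceil$. By induction, $|y_{k+1}-y_k-1|\leq1/4$ for $k<k_0$. So $\re y_k\geq\re y_0+3k/4$ for $k\leq k_0$.

For $k_0\leq k\leq2K$ put $d_k={\rm dist}(k,n\mathbb Z)+kn^{\delta-1}$. Considering $k\leq n/2$ and $k\geq n/2$ separately, we find that, uniformly in $k$,
$$d_k\geq\min\{\sqrt n,n^\delta/2\},\qquad(1+k/n)\log n=o(d_k).$$
Now
\begin{equation}\label{var}
y_k=\mu^ky_0+b\,\frac{\mu^k-1}{\mu-1}+\sum_{j<k}\mu^{k-1-j}E_j .
\end{equation}
By \eqref{Lam}, $|\mu^j|\asymp1$ for $j\leq2K$, and the middle term has modulus $\asymp d_k$. Assume inductively that $|y_j|$ is at least half the modulus of the corresponding middle term for $k_0\leq j<k$. The sum of $1/d_j$ over $n$ consecutive indices is $O(\log n)$. So the first and last terms of \eqref{var} are $O((1+k/n)\log n)=o(d_k)$. This continues the induction, and $|y_k|\asymp d_k$. Statement (1) follows.

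Group the indices $k\geq k_0$ according to the nearest multiple of $n$. We get
$$\sum_{k\leq2K}|y_k|^{-2}=O\Big(1+\sum_{1\leq i\leq3n}\frac1{in^\delta}\Big)=O(1).$$
Hence $|dy_k/dy_0|=\prod_{j<k}|\mu+O(|y_j|^{-2})|\asymp1$. For $K\leq k\leq2K$ we have $|y_k|\asymp d_k\asymp n$, so $|G_n^k(z)|\asymp n^{-1/q}$. Since $w'(z)=z^{-q-1}$, this gives (2).

For (3), let $y_*=b/(1-\mu)$, so that $|y_*|\sim n/2\pi$. By \eqref{var}, $y_K-y_*=\mu^K(y_0-y_*)+o(n)$, and $|\mu^K|\to e$. Thus $|y_K-y_*|>2|y_*|$. While this inequality holds, $|y_k|\geq|y_*|$, and each step increases $|y_k-y_*|$ by at least
$$2(|\mu|-1)|y_*|-C/|y_*|>0.$$
So $y_k\to\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{large}}

Choose $\delta$ with $t<(2-\delta)q_i/(q_i+1)$ for all $i$. Let $g_n=f_\tau$, where
$$\tau_i=\theta_i-q_i^{-2}\big(2\pi\sqrt{-1}/n+n^{\delta-2}\big).$$
Then \eqref{Lam} holds at every $\alpha_i$. Write $g=f_\theta$. Let $P$ be the closure of its postcritical set, together with $\infty$ in the polynomial case. By Lemma \ref{limit}(1), no critical point of $g$ lands on a parabolic cycle. To treat the $i$-th basin we work at $\alpha=\alpha_i$. To treat the basin of infinity we work at $\alpha=\alpha_1$.

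\emph{Step 1. An invariant path.} We find a Fatou component $\Omega=F(\Omega)$ of $g$ and a path $\gamma:[0,\infty)\to\Omega\cap\Pi_-$ with $\gamma(s+1)=G(\gamma(s))$.

For the $i$-th basin, take $z$ with $\re w(z)=-2R$ and with ${\rm Im}\,w(z)$ very large. A short path from $z$ to $G(z)$ lies in $\Pi_-$ and in an attracting petal. Its images under $G$ form $\gamma$, and $\Omega$ is an immediate parabolic basin. For the basin of infinity, let $\Omega$ be that basin. Some external ray fixed by $F$ lands at $\alpha$ \cite[\S18]{M}, and we take its tail as $\gamma$.

In both cases $F:\Omega\to\Omega$ has degree at least two. For large $n$, any given compact subset of $\Omega$ lies in the basin $A_n$ of $g_n$ which we are treating. In the first case this follows from Lemma \ref{orbit}(3).

\emph{Step 2. A returning branch.} The point $\alpha$ is not a critical value of $F$. So $F$ has an inverse branch $\phi\neq G$ near $\alpha$ which maps the tail of $\gamma$ into $\Omega$. The point $\phi(\alpha)$ is a nonperiodic preimage of $\alpha$, so it is not in $P$. Choose a small disk $D$ centered at $z=0$ with $\phi(\ov D)\cap P=\emptyset$.

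Choose $R_1\geq R$ with $\{|w|>R_1\}\Subset D$. The postcritical points approach $\alpha$ with $\re w\to+\infty$. So we may also assume that $\Pi=\{\re w<-R_1\}$ avoids $P$. Pick $a\in\gamma$ such that $\gamma$ stays in $\Pi$ from $a$ on. Join $a$ to $\phi(a)$ in $\Omega\setminus P$, and apply Lemma \ref{pull}. Along a nonconstant $G$-orbit tending to $\alpha$ we have $\re w\to-\infty$, and $G(\Pi)\subset\Pi$. By compactness, the pulled back path and disk eventually lie in $\Pi$.

We obtain an inverse branch $\chi$ of an iterate of $F$, defined near $\ov D$, with $\chi(\ov D)\subset\Pi$. We also obtain paths $\sigma_0$ from $a$ to $G(a)$ and $\sigma_1$ from $a$ to $\chi(a)$, both in $\Omega\cap\Pi$. Let $L_-\subset\Pi$ be a compact neighborhood of $\chi(\ov D)\cup\sigma_0\cup\sigma_1$.

\emph{Step 3. The system.} For large $n$, the branch $\chi$ persists as a branch $\chi_n$ for $g_n$, with $\chi_n(\ov D)\subset L_-$. Adding short segments, we get paths $\sigma_{0,n}$ from $a$ to $G_n(a)$ and $\sigma_{1,n}$ from $a$ to $\chi_n(a)$, both in $L_-\cap A_n$. Fix an integer $k_1>2\max_{L_-}|w|$ and put
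$$\varphi_k=G_n^k\circ\chi_n,\qquad k\in k_1\mathbb Z\cap[K,2K].$$
By Lemma \ref{orbit}(1), all the sets $G_n^k(L_-)$ with $k\leq2K$ lie in $D$, and those with $k\geq k_1$ avoid $L_-$. So the sets $\varphi_k(\ov D)$ are pairwise disjoint. The path
$$\sigma_{0,n},\ G_n(\sigma_{0,n}),\ \dots,\ G_n^{k-1}(\sigma_{0,n}),\ G_n^k(\sigma_{1,n})$$
joins $a$ to $\varphi_k(a)$ in $D\cap A_n$. There are $M\asymp n^{2-\delta}$ branches, and by Lemma \ref{orbit}(2) we may take $\varrho\asymp n^{-1-1/q}$. The exponent tends to $(2-\delta)q/(q+1)>t$. \qed

\section{Local Hausdorff dimension via perturbation}\label{s5}

\begin{pro}\label{transfer}
Let $f$ be attached to $\HH$. Suppose that every attracting basin of $f$ has a repelling system of exponent at least $t$. Then for $1\leq l\leq r$,
$$\Hd(\partial_{\rm acc}\HH\cap\mathfrak M_l,\,f)\geq\dim\XX-l(2-t).$$
\end{pro}

\begin{proof}
Let $P$ be the closure of the postcritical set of $f$, together with $\infty$ in the polynomial case. It is countable and accumulates only at attracting cycles. Choose a small disk $B_j$ around $x_j$ with $B_j\cap P=\{x_j\}$. We may assume that $f^{p_j}$ is injective near $\ov{B_j}$ and that its local inverse $G_j$ contracts $\ov{B_j}$ into $B_j$. The branch $G_j$ persists as $G_{j,g}$ for $g$ near $f$. Definition \ref{attached} gives $f_k\in\HH$ tending to $f$ with
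\begin{equation}\label{start}
f_k^{n_j}(c_j)=G_{j,f_k}^{s_{j,k}}(b_{j,k}),\qquad b_{j,k}\to b_j\in B_j\setminus J(f).
\end{equation}
Since $b_j\neq x_j$, we have $s_{j,k}\to\infty$.

\emph{Step 1. Bringing the systems into $B_j$.} Take a system $(D,a,\varphi_1,\dots,\varphi_M)$ for the basin containing $b_j$. We suppress its dependence on $j$. The Fatou component $U$ of $a$ contains all points $\varphi_{i_1}\circ\cdots\circ\varphi_{i_n}(a)$. In particular $U$ is periodic.

The limit set is uncountable, so some composition $\varphi$ of the $\varphi_i$ satisfies $\varphi(\ov D)\cap P=\emptyset$. An iterate of $f$ maps the component of $b_j$ onto $U$. Compose $\varphi$ with an inverse branch of this iterate, so that $a$ is sent into the component of $b_j$. Join $b_j$ to the image of $a$ in this component, avoiding $P$, and apply Lemma \ref{pull}.

After replacing $b_j$ by a suitable $G_j^s(b_j)$, which preserves the form of \eqref{start}, we obtain an inverse branch $\chi_j:\ov D\to B_j$ and a path from $b_j$ to $\chi_j(a)$ in $B_j\setminus J(f)$.

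\emph{Step 2. Trees which move holomorphically.} Let $B_j'\Subset B_j\setminus J(f)$ be a small disk around $b_j$. Take an arbitrarily small box $\UU$ around $f$. We require the following on a neighborhood of $\ov\UU$.
\begin{itemize}
\item The branches persist as $G_{j,g}$, $\chi_{j,g}$ and $\varphi_{i,g}$, with the same inclusions and the same bound $\varrho$.
\item Our finitely many paths, extended by short segments to the points $\chi_{j,g}(a)$ and $\varphi_{i,g}(a)$, lie in attracting basins of $g$.
\item So do the disks $B_j'$ and the $m$ critical points other than the $c_j$.
\end{itemize}

Let $\Sigma_j=\{1,\dots,M\}^{\mathbb N}$. For $\omega\in\Sigma_j$, the point
$$X_g(\omega)=\lim_{n\to\infty}\varphi_{\omega_1,g}\circ\cdots\circ\varphi_{\omega_n,g}(a)$$
is holomorphic in $g$. For $b\in B_j'$ we define a path $\xi\mapsto\Gamma_{j,g}(b,\omega,\xi)$ from $[0,\infty]$ to $B_j$. It runs straight from $b$ to $b_j$, and then to $\chi_{j,g}(a)$. It continues through the points $\chi_{j,g}\circ\varphi_{\omega_1,g}\circ\cdots\circ\varphi_{\omega_n,g}(a)$ along the images of the given paths, and ends at $\chi_{j,g}(X_g(\omega))$. It is continuous in all variables and holomorphic in $g$. For $\xi<\infty$ it lies in an attracting basin of $g$.

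\emph{Step 3. Sliding the critical orbits.} Fix $k$ so large that $f_k\in\UU$ and $b_{j,k}\in B_j'$, and that $G_{j,g}^{s_{j,k}}(B_j)$ lies within $\varepsilon/10$ of $x_j(g)$ for all $g\in\UU$. Consider the system
$$g^{n_j}(c_j)=G_{j,g}^{s_{j,k}}\big(\Gamma_{j,g}(b_j',\omega_j,\xi_j)\big),\qquad1\leq j\leq r.$$
By Fact \ref{solve}, it has a unique solution $g\in\UU$ for each $(\lambda,\nu)\in\VV$ and each choice of $b_j'\in B_j'$, $\omega_j\in\Sigma_j$ and $\xi_j\in[0,\infty]$. The solution depends continuously on these data.

Fix the $\omega_j$. The solutions with all $\xi_j$ finite are hyperbolic and form a connected set. By \eqref{start} this set contains $f_k$, so it lies in $\HH$.

Let $\mathcal E$ be the set of solutions with $\xi_j=\infty$ for $j\leq l$ and $\xi_j=0$ for $j>l$. Each $g\in\mathcal E$ is the end of a path in $\HH$. Its critical points $c_1,\dots,c_l$ land in the hyperbolic sets generated by the systems, and the others are attracted. So $g$ has no parabolic cycle. It has no recurrent critical point in $J(g)$, hence no irrationally indifferent cycle, by Ma\~n\'e's theorem \cite{Ma}. Therefore $\mathcal E\subset\partial_{\rm acc}\HH\cap\mathfrak M_l$.

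\emph{Step 4. The dimension of $\mathcal E$.} Give $\Sigma_j$ the metric ${\rm d}(\omega,\omega')=\varrho^n$, where $n$ is the length of the common initial word. Points $X_g(\omega)$ with different first letters are a definite distance apart, and lie in a fixed compact subset of $D$. Koebe's one-quarter theorem then gives
$$|X_g(\omega)-X_g(\omega')|\geq c\,{\rm d}(\omega,\omega').$$
For $g\in\mathcal E$ and $j\leq l$, the point $X_g(\omega_j)$ is an iterate of $c_j$ of fixed order, so it is a Lipschitz function of $g$. By Cauchy's estimate, the maps $g\mapsto X_g(\omega)$ are Lipschitz uniformly in $\omega$. If $g,g'\in\mathcal E$ correspond to $\omega_j,\omega_j'$, it follows that
$$c\,{\rm d}(\omega_j,\omega_j')\leq|X_g(\omega_j)-X_{g'}(\omega_j')|+|X_{g'}(\omega_j')-X_g(\omega_j')|\leq C\|g-g'\|.$$
For $j>l$, the point $b_j'$ is also an iterate of $c_j$ of fixed order. Hence the data are determined by $g$, and they define a Lipschitz map of $\mathcal E$ onto
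$$\VV\times\prod_{j>l}B_j'\times\prod_{j\leq l}\Sigma_j .$$
The uniform Bernoulli measure on $\Sigma_j$ gives mass $O(s^t)$ to balls of radius $s$. Apply the mass distribution principle to the product of these measures with Lebesgue measure. We get
$$\Hd(\mathcal E)\geq(\dim\XX-2r)+2(r-l)+lt.$$
Since $\mathcal E\subset\UU$ and $\UU$ is arbitrarily small, the proof is complete.
\end{proof}

\section{Proof of the main theorems}\label{s6}

\begin{proof}[Proof of Theorem \ref{local}]
By Proposition \ref{seed}, there is a reduced map $f$ attached to $\HH$. Let $g_0=f_\theta$ be a parabolic limit of $f$. It is geometrically finite with $m$ parabolic cycles. It lies in $\partial\HH$, because all $f_\tau$ with $\tau\in\mathbb H^m$ do.

Let $\mathcal N$ be an open neighborhood of $g_0$, and let $t<2$. The family $f_\tau$ extends holomorphically near $\theta$. So $\mathcal N$ contains a parabolic limit of $f$ with $2q_i/(q_i+1)>t$ for all $i$. Proposition \ref{large} gives a map $f_\tau\in\mathcal N$, attached to $\HH$, to which Proposition \ref{transfer} applies. Hence
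$$\Hd(\partial_{\rm acc}\HH\cap\mathfrak M_l\cap\mathcal N)\geq\dim\XX-l(2-t).$$
Let $t\to2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $m\geq1$, apply Theorem \ref{local}. If $m=0$, then $\XX=\PP_d$ and $\HH$ is the shift locus, which is connected \cite{DP}. Let $\mathcal O$ be the open set of polynomials with at least $d-2$ escaping critical points. In $\mathcal O$, the bifurcation locus is $\partial\HH\cap\mathcal O$.

This set is nonempty. For $d=2$ it is the boundary of the Mandelbrot set. For $d\geq3$ and small $\epsilon\neq0$, the polynomials $z^2+c+\epsilon z^d$, $0\leq c\leq2$, give a path in $\mathcal O$ after normalization. Its end $c=2$ is in $\HH$, and its end $c=0$ is not. A nonempty bifurcation locus in a holomorphic family of rational maps has full Hausdorff dimension \cite{Mc2}, which completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nlc}]
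Let $\HH\subset\PP_3$ be the shift locus, and let $f\in\partial\HH\cap\mathfrak M_1$. One critical point $c$ lies in $J(f)$. The map $f$ has no attracting cycle, so the other critical point $c'$ escapes, and all cycles are repelling.

Take the disk bounded by an equipotential between $c'$ and $f(c')$. Its preimage consists of two disks $W_1,W_2$ with disjoint closures, as in \cite{BH}. For $g$ in a small ball around $f$, the filled Julia set lies in $W_1\cup W_2$ and $c'$ escapes. For $g\in\partial\HH$ in this ball, the orbit of $c$ is therefore bounded, and its itinerary in $\{1,2\}^{\mathbb N}$ is continuous in $g$. If $\partial\HH$ were locally connected at $f$, this itinerary would be constant near $f$ on $\partial\HH$.

Every periodic itinerary is realized by a cycle of $f$. Choose a cycle of period at least $3$ whose itinerary is not a tail of that of $c$. The functions $g\mapsto g^n(c)$ are not normal at $f$. By Montel's theorem, there are maps $g$ arbitrarily close to $f$ for which $c$ lands on the continuation of this cycle. This relation does not hold on the whole ball, which meets $\HH$. Since the cycle is repelling, the functions are not normal at $g$ either, so $g\in\partial\HH$. The itinerary of $c$ at $g$ differs from that at $f$, a contradiction.
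\end{proof}

\end{document}
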